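# The section conjecture over $\mathbb Q$ for curves dominating a Shimura curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Grothendieck's section conjecture for curves over $\mathbb Q$ that dominate suitable quotients of quaternionic Shimura curves, among them all curves $y^2=ax^6+b$. No hypothesis is made on Mordell–Weil or Shafarevich–Tate groups.

## §0. Introduction

Let $X$ be a smooth, geometrically connected hyperbolic curve over $\mathbb Q$. Its geometric and arithmetic fundamental groups form an exact sequence
$$1\to\Delta\to\Pi\to G_{\mathbb Q}\to1.\tag{0.1}$$
A continuous section of (0.1) is *geometric* if its image lies in a decomposition group of a rational point of the smooth compactification of $X$. Grothendieck's *section conjecture* predicts that every section is geometric. When $X$ is proper, a section is called *Selmer* if, for every prime $p$, its restriction to $G_{\mathbb Q_p}$ comes from a point $x_p\in X(\mathbb Q_p)$.

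A section is determined by its localisations. This was proved in [Saïdi] for the prosolvable quotient of $\Delta$, and in [Porowski] for $\Delta$ itself. By [OpenAI], Theorem 1.1, every section of a proper hyperbolic curve over a $p$-adic field comes from a point. What remains of the conjecture is the following local-global problem.

**Question A.** *Is every Selmer section geometric?*

The answer is positive if $X$ maps non-trivially to an abelian variety of rank zero without divisible elements in its Shafarevich–Tate group (cf. [Stoll]). The case of Fermat curves is reduced to this one in [Zhou]. In general, only finitely many $x_p$ can occur for each $p$ (cf. [Betts-Stix]).

For curves carrying suitable abelian schemes, modularity produces a point of the moduli space with the same Galois representations as the section. This idea is due to [Helm-Voloch]. To go further one needs an *isogeny theorem for sections*. Faltings' proof does not apply, since a section has no height. For affine curves, [Stix] and [Steklov] use units instead, under integrality hypotheses. We prove such an isogeny theorem for compact Shimura curves.

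Let $D$ be an indefinite division quaternion algebra over $\mathbb Q$ of discriminant $d$, with maximal order $O$. Put $G=D^\times$, and let $\mathbf X=\varprojlim X_U$ be its tower of Shimura curves over $\mathbb Q$. Let $\nu=\prod_{\ell\mid d}\nu_\ell$ be a **non-trivial** quadratic character of $\prod_{\ell\mid d}\mathbb Q_\ell^\times$. Write
$$N=\prod_{\ell\mid d}D_\ell^\times\times\prod_{\ell\nmid d}O_\ell^\times,\qquad N_\nu=\operatorname{Ker}(\nu\circ\mathrm{nrd}:N\to\pm1),$$
$$\Gamma=N_\nu/(N_\nu\cap\mathbb Q^\times),\qquad \mathcal X_\nu=[\mathbf X/\Gamma].$$
The proper orbifold $\mathcal X_\nu$ is an étale double cover of the full Atkin–Lehner quotient. Unramified characters $\nu$ give the quotients by the index two subgroups of the Atkin–Lehner group.

Our main result is the following.

**Theorem B.** *Assume that $X$ is proper and has a non-constant $\mathbb Q$-morphism to some $\mathcal X_\nu$. Then every Selmer section of $X$ is geometric.*

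Theorem B is independent of [OpenAI]. Combining the two gives the next statements.

**Theorem C.** *The section conjecture holds for every hyperbolic curve over $\mathbb Q$, proper or affine, with a non-constant $\mathbb Q$-morphism to some $\mathcal X_\nu$.*

**Corollary D.** *Let $t:X\to\mathbb P^1_{\mathbb Q}$ be non-constant. Assume its ramification indices above $0,1,\infty$ are divisible by $6,2,6$ respectively, or by $4,3,4$ respectively. Then the section conjecture holds for $X$. In particular, for all $a,b,c\in\mathbb Q^\times$ it holds for the smooth proper models of*
$$y^2=ax^6+b,\qquad y^3=ax^4+b,\qquad ax^6+by^6=cz^6,$$
*and for all curves dominating them.*

Thus every proper curve over $\mathbb Q$ has a double cover $y^2=f^6+1$ all of whose quadratic twists satisfy the conjecture. We do not answer Question A for arbitrary curves. The proof uses both the base field $\mathbb Q$ and the condition $\nu\neq1$.

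In §1 we attach a point $\mathbf b$ to a section $s$ by modularity. In §2 we attach étale classes to modular forms of weight one. In §3, global reciprocity for their cup products gives explicit $p$-adic equations for the pair $(x_p,\mathbf b)$. In §4 we show that infinitely many of these equations come from a single theta function on $U(2,2)$. In §5, Ratner's theorem shows that this function would vanish identically unless $x_p$ and $\mathbf b$ had the same reduction.

The cup products are modelled on those of [Kato] and [Darmon-Rotger]. The passage to $U(2,2)$ follows the isogeny tricks of Tate and Zarhin, and the use of unipotent flows follows [Cornut-Vatsal].

## §1. Selmer sections and abelian surfaces

Until the proof of Theorem B is complete, $X$ is proper and $s$ is a Selmer section. A *neighbourhood* of $s$ is a finite étale cover defined by an open subgroup containing $s(G_{\mathbb Q})$. The limit $\tilde X$ of the neighbourhoods has fundamental group $G_{\mathbb Q}$, and has a $\mathbb Q_p$-point above each $x_p$.

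The first lemma is a variant of [Stoll], Theorem 8.2 (see also [Porowski1]).

**Lemma 1.1.** *Let $K$ be a number field and $Z\subset X(\bar{\mathbb Q})$ a finite set. Assume that, for all $p$ split in $K$ outside a set of density zero, $x_p$ is congruent to a point of $Z$ modulo a prime above $p$. Then $s$ is geometric.*

*Proof.* We may assume that $K$ is Galois and that $Z\subset X(K)$ is Galois stable. Let $J$ be the Jacobian. For $z\in Z$, the difference between $s$ and the section of $z$ is a class $c_z\in H^1(K,\prod_\ell T_\ell J)$. Its localisation at $v\mid p$ is the Kummer class of $x_p-z$. Suppose that all $c_z$ are non-zero.

If $c_z$ is torsion, then $x_p-z$ is a fixed non-zero torsion point, so its reduction is non-zero for almost all $v$. Otherwise some $\ell$-component of $c_z$ has infinite order. Let $m$ be the product of the primes $\ell$ so chosen, and put $K_\infty=K(J[m^\infty])$.

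By a theorem of Serre, $H^1(\mathrm{Gal}(K_\infty/K),V_\ell J)=0$ (cf. [Saïdi], proof of Proposition 2.2). Hence these components restrict to non-zero homomorphisms $G_{K_\infty}\to T_\ell J$. Their kernels have measure zero, so some $\tau\in G_{K_\infty}$ lies in none of them. If $\mathrm{Frob}_v$ is close to $\tau$, then each corresponding $x_p-z$ fails to be divisible by some power of $\ell$, so it has non-zero reduction. Such $v$ have positive density, a contradiction.

So some $c_z$ vanishes. Then $x_p=z$ in $X(K_v)$ for all $v$, and $z\in X(\mathbb Q)$. Apply the same argument to each neighbourhood and its fibre over $z$. The resulting rational points are compatible, and give a rational point of $\tilde X$. ∎

From now on we fix a non-constant map $X\to\mathcal X_\nu$. A point of $\mathbf X$ is an abelian surface with an action of $D$ and a full level structure, up to isogeny. The $\Gamma$-torsor $\mathbf X$ becomes trivial on $\tilde X_{\bar{\mathbb Q}}$. This gives a map $\mathbf s:\tilde X_{\bar{\mathbb Q}}\to\mathbf X_{\bar{\mathbb Q}}$ and a homomorphism $\rho:G_{\mathbb Q}\to\Gamma$ with
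$${}^\tau\mathbf s=\mathbf s\,\rho(\tau)\qquad(\tau\in G_{\mathbb Q}).\tag{1.1}$$

Choose a neat compact open subgroup $U_0\subset N_\nu$, normal in $N$, and a Galois number field $K$ with $\rho(G_K)\subset U_0$. We enlarge $K$ when needed. The local points of $\tilde X$ give abelian surfaces $A_v/K_v$ with an action of $O$, whose Tate modules are given by $\rho|_{G_{K_v}}$. So the representations $\rho_\ell:G_K\to D_\ell^\times$ form a compatible system of weight one with integral traces. They are de Rham, with Hodge–Tate weights $0,1$.

**Proposition 1.2.** *Assume that $s$ is not geometric. Then there is a point $\mathbf b\in\mathbf X(\bar{\mathbb Q})$ without complex multiplication such that*
$${}^\tau\mathbf b=\mathbf b\,\rho(\tau)\qquad(\tau\in G_{\mathbb Q}).\tag{1.2}$$
*Its abelian surface $B/K$ has ordinary reduction at a set of places of density one.*

*Proof.* We first twist $\rho$, as in [Ribet]. Lift $\rho$ to a map $\tilde\rho:G_{\mathbb Q}\to N_\nu$ extending $\rho|_{G_K}$, whose failure to be a homomorphism is a $2$-cocycle of $\mathrm{Gal}(K/\mathbb Q)$ in $\mathbb Q^\times$. By Tate's theorem $H^2(G_{\mathbb Q},\bar{\mathbb Q}^\times)=0$ (trivial action), a locally constant scalar function turns the $\tilde\rho_\ell$ into representations $\varrho_\ell:G_{\mathbb Q}\to GL_2(\bar{\mathbb Q}_\ell)$. After enlarging $K$, we have $\varrho_\ell|_{G_K}=\rho_\ell$.

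Each $\varrho_\ell$ is irreducible, since no de Rham character of $G_{\mathbb Q}$ has weight one. It is also odd. Indeed, for a complex conjugation $c$, the action on $\pi_0(\mathbf X)$ shows that $n=\mathrm{nrd}\,\tilde\rho(c)$ is a negative rational number, and $\tilde\rho(c)^2=m$ is rational. At each $\ell$, either $\tilde\rho_\ell(c)$ is scalar and $m=n$, or it has trace zero and $m=-n$. In the first case $n$ would be a square in every $\mathbb Q_\ell$, which is impossible.

By [Pan], for $\ell\ge5$ every odd, irreducible, finitely ramified, two-dimensional de Rham representation of $G_{\mathbb Q}$ with distinct Hodge–Tate weights is modular up to a Tate twist. So there is a newform $g$ of weight two with the same Frobenius polynomials over $K$ as $\rho$. All $\rho_\ell$ are semisimple, so they are isomorphic over $G_K$ to the representations of $g$.

Suppose that $g$ has complex multiplication. After enlarging $K$, all the groups $\rho_\ell(G_K)$ are abelian, and the reduction $\bar A_v$ is ordinary for almost all $v$ of degree one. By Tate's theorem, $\mathrm{End}_O(\bar A_v)\otimes\mathbb Z_\ell$ contains $\rho_\ell(G_K)$ for $v\nmid\ell$. Two fixed non-scalar Frobenius elements, at places of different residue characteristics, therefore bound the discriminant of the order $\mathrm{End}_O(\bar A_v)$. So the canonical lifts of the $\bar A_v$ lie in a finite set of CM points. By Lemma 1.1, $s$ is geometric, contrary to assumption.

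Hence $g$ is not of CM type. Its trace is non-zero at a set of primes of density one, which will give the last assertion. The $\rho_\ell$ are absolutely irreducible, and residually so for almost all $\ell$.

Let $A_g$ be the abelian variety of $g$, of dimension $e$. Then $V_\ell(A_g^2)\cong D_\ell^{\,e}$ over $G_K$ for all $\ell$. By Faltings' theorem, $\mathrm{End}_K^0(A_g^2)\cong M_e(D)$. Thus $A_g^2$ is isogenous to $B^e$, for a surface $B/K$ with $\mathrm{End}^0B=D$ and $V_\ell B\cong D_\ell$. These isomorphisms can be chosen $D$-linear, and integral for almost all $\ell$. They define a point $\mathbf b$ satisfying (1.2) for $\tau\in G_K$.

By Faltings' theorem again, such a point is unique up to the centre $\hat{\mathbb Z}^\times/\pm1$. So ${}^\tau\mathbf b=\mathbf b\rho(\tau)z(\tau)$ for a central character $z$ of $\mathrm{Gal}(K/\mathbb Q)$. Let $\tau$ be a Frobenius element at a good prime $p$ with non-zero trace. Away from $p$, both $\rho(\tau)$ and $\rho(\tau)z(\tau)$ are represented by quasi-endomorphisms of abelian surfaces over $\bar{\mathbb F}_p$, so both have rational trace. Hence $z(\tau)$ is trivial away from $p$. Every class in $\mathrm{Gal}(K/\mathbb Q)$ contains two such primes, so $z=1$. ∎

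## §2. Étale classes attached to forms of weight one

Fix a prime $p\ge5$ not dividing $d$, and identify $\mathbb C$ with $\mathbb C_p$. All levels $U$ are now neat, and maximal at $p$.

An idempotent of $O_p=M_2(\mathbb Z_p)$ cuts out of the universal surface $A$ a $p$-divisible group $\mathcal G$ of height two. Let $\mathcal T$ be its Tate module and $\omega$ its sheaf of invariant differentials. The polarisation gives $\wedge^2\mathcal T=\mathbb Z_p(1)$ and $\omega^2=\Omega^1$. For a finite subgroup $C\subset\mathcal G$ we write $A/C$ for the corresponding quotient of $A$. For a form $f$, we write $f_C$ for the pullback of $f(A/C)$ to $A$.

Let $X_0(p^n)\to X_U$ classify cyclic subgroups $C_n\subset\mathcal G$ of order $p^n$. Let $\mathcal D_n$ be the direct image of $\mathrm{Hom}(C_n,\mathbb Z/p^n)$, and let $\mathcal D=\varprojlim\mathcal D_n$ be the limit under traces. Thus $\mathcal D$ is dual to the continuous functions of degree $-1$ on primitive vectors of $\mathcal T$. Integrating $\langle P,Q\rangle^{-1}$ over the bases $(P,Q)$ of $\mathcal T$ gives a pairing
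$$\mathcal D(1)\otimes\mathcal D(1)\to\mathbb Z_p(1).\tag{2.1}$$

Let $\mathfrak Y$ be the ordinary locus of the formal model of $X_U$, and put $M=H^0(\mathfrak Y\hat\otimes O_{\mathbb C_p},\omega)$. Let $\mathrm{Fr}:\mathfrak Y\to\mathfrak Y$ be the quotient by the canonical subgroup. Let $\mathfrak Y_n\subset X_0(p^n)$ be the locus where $C_n$ is étale. It is a copy of $\mathfrak Y$, and the map $\mathfrak Y_{n+1}\to\mathfrak Y_n$ is $\mathrm{Fr}$.

Write $q$ for the Serre–Tate coordinate on a residue disc of $\mathfrak Y$, and $y_n=q^{1/p^n}$ for the coordinate on $\mathfrak Y_n$. We have $\Omega^1\otimes(\mathcal T^{\text{ét}})^{-1}=\omega$, and the square of the canonical basis of $\omega$ is $d\log q$ (cf. [Katz]). The trace of differentials along $\mathrm{Fr}$ is the operator
$$U_ph(q)=p^{-1}\sum_{y^p=q}h(y)$$
on $M$.

A class $\xi\in H^1(X_{U,\bar{\mathbb Q}},\mathcal D(1))$ is represented locally on $\mathfrak Y_n$, modulo $p^n$, by the Kummer class of a unit. Taking $d\log$ and passing to the limit under traces gives elements
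$$\delta_n\xi\in M,\qquad U_p\,\delta_{n+1}\xi=\delta_n\xi .$$

Call an automorphic representation $\pi$ of $G$ *admissible* if it is holomorphic of weight one, unramified at $p$, and killed by $T_p$. Let $\pi^p$ be its space of holomorphic forms of level prime to $p$. By Jacquet–Langlands and Deligne–Serre, $\pi$ has an irreducible Artin representation $r$. We normalise $r$ so that $\mathrm{Frob}_\ell$ has polynomial $x^2-T_\ell x+\ell S_\ell$, where the correspondences act by direct image. The eigenvalues of $\mathrm{Frob}_p$ are then $\pm\alpha$ for a root of unity $\alpha$. Let $e_\pm$ be eigenvectors.

**Proposition 2.1.** *There is a $G_{\mathbb Q}\times G(\mathbb A_f^p)$-equivariant map*
$$j:r\otimes\pi^p\to\varinjlim_U H^1(X_{U,\bar{\mathbb Q}},\mathcal D(1))\otimes\mathbb C$$
*such that $\delta_1j(e_+\otimes f)=f-\alpha f_{C_1}$ and $\delta_1j(e_-\otimes f)=0$.*

*Proof.* This is the weight one specialisation of the theory of Hida, Mazur–Wiles and [Ohta]. We give the argument in the form we need.

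Let $u$ act by direct image through the correspondence $(A,C_n)\mapsto\sum_{C\not\subset C_n}(A/C,\text{image of }C_n)$, where $C$ has order $p$. Let $S$ be the direct image under multiplication of the tame level structure by $p$. The only branch of $u$ that lands in $\mathfrak Y_n$ is $\mathrm{Fr}$, so $\delta_1u=U_p\delta_1$.

The sheaves $\mathcal D_n/p$ have no geometric $H^0$ or $H^2$, because $C_1$ has non-trivial monodromy. The operator $u$ commutes with the traces. Modulo $p$, its action at level $n+1$ factors through the trace to level $n$. Hence the $u$-ordinary part $\mathbb H$ of $H^1(X_{U,\bar{\mathbb Q}},\mathcal D(1))$ is free of finite rank, and $\mathbb H/p$ is the ordinary part of $J_1[p]^\kappa$. Here $J_1$ is the Jacobian of $X_1(p)$, and $\kappa$ is a non-trivial character of $\mathbb F_p^\times$.

Over $\mathbb Z_p[\mu_p]$ the curve $X_1(p)$ is semistable. Its special fibre consists of two Igusa curves $\mathrm{Ig},\mathrm{Ig}'$ meeting at the supersingular points, which $\mathbb F_p^\times$ fixes (cf. [Buzzard]). We take $\mathrm{Ig}$ to lie over $\mathfrak Y_1$. So $J_1[p^\infty]^\kappa$ has good reduction, built from the $\kappa$-parts of the Jacobians of these two curves.

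On the first Jacobian, $u$ is the Frobenius. On the second, all branches of $u$ are étale isogenies, so $u$ is $S$ times the Verschiebung. Therefore the étale quotient of $\mathbb H/p$ is $\mathrm{Jac}(\mathrm{Ig})[p](\bar{\mathbb F}_p)^\kappa$, and its connected part is multiplicative. Let $\Phi\in G_{\mathbb Q_p(\mu_p)}$ lift the arithmetic Frobenius. It acts as $u$ on the étale quotient and as $Su^{-1}$ on the connected part.

The reduction of $M$ is the $\kappa$-part of the differentials on the ordinary locus of $\mathrm{Ig}$, and $U_p$ is the Cartier operator. Differentials in its semisimple part have at most simple poles, and their residues vanish because $\kappa\ne1$. By Serre's description of logarithmic differentials, $d\log$ identifies $\mathrm{Jac}(\mathrm{Ig})[p](\bar{\mathbb F}_p)^\kappa\otimes\bar{\mathbb F}_p$ with this semisimple part. This map is the reduction of $\delta_1$.

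Let $M'$ be the summand of $M$ on which $(U_p,S)$ have residual eigenvalues $(\alpha,-\alpha^2)$. Let $\mathbb H'$ be the summand of $\mathbb H\otimes O_{\mathbb C_p}$ on which $(u,S,\Phi)$ have residual eigenvalues $(\alpha,-\alpha^2,\alpha)$. The connected part does not contribute to $\mathbb H'$, since there $\Phi$ would have eigenvalue $-\alpha$. By Nakayama's lemma, $\delta_1:\mathbb H'\to M'$ is an isomorphism.

Now let $f\in\pi^p$. Then $Sf=-\alpha^2f$, so $f_{C_1}=-\alpha^{-2}f(y_1)$. For the canonical subgroup $C$ we have $f_C=pf(q^p)$. The relation $\sum_Cf_C=0$ thus reads $U_pf=\alpha^2f(q^p)$. It follows that
$$f-\alpha f_{C_1}=f(y_1^p)+\alpha^{-1}f(y_1)$$
is a $U_p$-eigenvector with eigenvalue $\alpha$.

Its preimage $\xi_f\in\mathbb H'[1/p]$ lies in the eigenspace of $\mathbb H\otimes\mathbb C$ on which $u=\alpha$ and the good Hecke operators act as on $\pi$. By the Eichler–Shimura relation, each $\tau\in G_{\mathbb Q}$ satisfies the characteristic polynomial of $r(\tau)$ on this eigenspace. Since $r$ is irreducible, the eigenspace is a sum of copies of $r$ (cf. [Boston-Lenstra-Ribet]). So $\Phi\xi_f=\alpha\xi_f$, and there is a unique equivariant $j$ with $j(e_+\otimes f)=\xi_f$.

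It remains to show that $\delta_1\Phi\xi=U_p\delta_1\xi$ for every inertia-invariant $\xi\in\mathbb H$, since this forces $\delta_1j(e_-\otimes f)=0$. Such a class descends to the maximal unramified extension. So locally $\delta_n\xi\equiv d\log g$ modulo $p^n$, for a unit $g$ with coefficients in $W(\bar{\mathbb F}_p)$. The norm of $g$ along $\mathrm{Fr}$ is congruent to $\Phi g$ modulo $p$. Hence $(U_p-\Phi)\,d\log g$ is the differential of an integral function, and $U_p^{n-1}$ kills it modulo $p^{n-1}$. Now let $n\to\infty$. ∎

From now on we twist the action of $G(\mathbb A_f^p)$, on weight one forms and on these classes, by the power $|\mathrm{nrd}|^{\pm1/2}$ that makes central characters of finite order. This compensates for the effect of isogenies on the Weil pairing. Products of forms, and cup products under (2.1), are then equivariant.

## §3. A reciprocity law

Let $Y$ be a smooth proper curve over a $p$-adic field $k$, and let $\mathcal B\in H^2(Y,\mathbb Z_p(1))$. Evaluating $\mathcal B$ and taking local invariants gives a homomorphism $\mathrm{Pic}^0Y\to\mathbb Z_p$. So there is a unique holomorphic differential $\partial\mathcal B$ with
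$$\mathrm{inv}\,\mathcal B(z)=\mathrm{Tr}_{k/\mathbb Q_p}\int_z\partial\mathcal B\qquad(z\in\mathrm{Pic}^0Y).$$
By the projection formula, $\partial\mathcal B$ does not change under finite extensions of $k$. We extend $\partial$ by $\mathbb C$-linearity.

Let $\pi$ be admissible. Let $j'$ be the map of Proposition 2.1 for $(\pi^\vee,\alpha^{-1})$, and let $e_\pm^\vee$ be the dual basis of $r^\vee$. For $\mathcal K=\sum f_i\otimes f_i'\in\pi^p\otimes\pi^{\vee p}$, put
$$\mathcal B_{\mathcal K}=\sum_i\sum_\pm j(e_\pm\otimes f_i)\otimes j'(e_\pm^\vee\otimes f'_i).$$
This tensor is Galois invariant. Since $\mathcal D$ has no geometric invariants, its factors descend uniquely to a number field unramified at $p$. We use the same symbol for its cup product under (2.1).

**Proposition 3.1.** $\partial\mathcal B_{\mathcal K}=\pm p^{-1}(T_p-p-1)\sum f_if_i'$.

*Proof.* Let $\xi,\xi'\in H^1(X_{U,k},\mathcal D(1))$, with $k$ unramified over $\mathbb Q_p$. Write $h_n=\delta_n\xi$ and $h'_n=\delta_n\xi'$. By the definition of (2.1), $\xi\cup\xi'$ is the corestriction of a class $\mathcal C$ on the curve $Y$ classifying two distinct subgroups $C,C'$ of order $p$. Where both are étale, with coordinates $y_1$ and $y_1'=\zeta_py_1$, we claim that
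$$\partial\mathcal C=\pm p^{-2}h_1(y_1)h'_1(y'_1)\,d\log q.\tag{3.1}$$

Call the right side $\varpi$. After enlarging $k$, a residue disc of this locus has ring $O_{k(\zeta_p)}[[t]]$. Let $\mathcal F=k(\zeta_p)\{\{t\}\}$ be the two-dimensional local field at its boundary. It suffices to prove that
$$\mathrm{inv}_{\mathcal F}(\exp a\cup\mathcal C)=\pm\mathrm{Tr}\,\mathrm{Res}(a\varpi)\qquad(a\in pO_{\mathcal F}).\tag{3.2}$$
To see this, take $\exp a=(t-t_P)/(t-t_Q)$, for points $P\equiv Q$ modulo $p$. By the reciprocity law for two-dimensional local rings (cf. [Saito]), the invariants at the height one primes sum to zero. So the left side of (3.2) is $\pm\mathrm{inv}\,\mathcal C(P-Q)$, while the right side is $\pm\mathrm{Tr}\int_Q^P\varpi$.

We prove (3.2) modulo $p^n$. Write $a$ as a trace from a finite unramified extension $k_n$ of $k$. By the projection formula we may then replace $k$ by $k_n$. We choose $k_n$ so that $\mathcal T^{\text{ét}}/p^n$ is trivial, and take for $q$ a coordinate over $k_n$ representing the extension class of $\mathcal G[p^n]$. It agrees with the Serre–Tate coordinate up to $p^n$-th powers, and the resulting errors tend to zero with $n$.

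Modulo $p^n$, the class $\mathcal C$ is the corestriction from $k_n(\zeta)\{\{y_n-1\}\}$ of
$$\pm\{g(y_n),g'(\zeta y_n)\}\otimes\zeta^{-1}.$$
Here $\zeta$ is a primitive $p^n$-th root of unity above $\zeta_p$. The series $g,g'$ have coefficients in $O_{k_n}$, and their logarithmic derivatives are $h_n,h_n'$ modulo $p^n$. They may be taken to be units, since their classes are norms from level $2n$.

We use the explicit formula of [Kurihara], Theorem 4.4. For $a$ divisible by $p$ it states that
$$\mathrm{inv}\big(\{\exp a,g,g'\}\otimes\zeta^{-1}\big)=\pm p^{-n}\,\mathrm{Tr}_{k_n(\zeta)/\mathbb Q_p}\mathrm{Res}\Big(a\,\frac{d\log g\wedge d\log g'}{d\log\zeta}\Big).$$
In our case the quotient is $h_n(y_n)h_n'(\zeta y_n)\,d\log y_n$. Summing over the $\zeta$ above $\zeta_p$ replaces $h'_n(\zeta y_n)$ by $p^{n-1}h'_1(y'_1)$. The residue is unchanged by the trace from $y_n$ to $y_1$, which replaces $h_n\,d\log y_n$ by $h_1\,d\log y_1$. As $d\log y_1=p^{-1}d\log q$, this proves (3.2), and hence (3.1).

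Apply (3.1) to $\mathcal B_{f\otimes f'}$. By Proposition 2.1 the terms with $e_-$ vanish, and we obtain
$$\partial\mathcal C=\pm p^{-2}(f-\alpha f_C)(f'-\alpha^{-1}f'_{C'}).$$
Both sides are algebraic, so this holds on all of $Y$. Now sum over $C\neq C'$, using $\sum f_C=\sum f'_C=0$ and $\sum f_Cf'_C=p\,T_p(ff')$. The result is $\pm p^{-1}(p+1-T_p)(ff')$. ∎

From now on assume that $s$ is not geometric, and let $\mathbf b$ be as in Proposition 1.2. Assume that $p$ splits in $K$, that $U_0$ is maximal at $p$, and that $B$ is ordinary at the place chosen by $\mathbb C\cong\mathbb C_p$.

Let $\mathbf x\in\mathbf X(\bar{\mathbb Q}_p)$ be the image under $\mathbf s$ of the $\mathbb Q_p$-point of $\tilde X$. Let $A/\mathbb Z_p$ be its abelian surface. By (1.1) and (1.2), the level structures give $O$-linear, Galois equivariant isomorphisms
$$\gamma_\ell:T_\ell A\to T_\ell B\qquad\text{for all }\ell.$$
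By Tate's theorems, $\gamma_p$ comes from an isomorphism $\mathcal G_A\to\mathcal G_B$, and the reductions $\bar A,\bar B$ are $O$-isogenous over $\mathbb F_p$. Let $\phi$ be their Frobenius endomorphism, and put $F=\mathbb Q(\phi)$. The prime-to-$p$ parts of $\phi$ and $p/\phi$ lie in $N_\nu$.

Let $\mathbb D$ be the deformation disc of $\mathcal G_{\bar A}$, and let $q_0\in1+pW(\bar{\mathbb F}_p)$ be the coordinate of $\mathcal G_A$. Since $B$ has no complex multiplication, it is not a canonical lift, so $q_0\ne1$.

Let $T$ be the correspondence $\mathcal G\mapsto\sum_C\mathcal G/C$ on $\mathbb D$. Here the special fibre of $\mathcal G/C$ is identified with $\mathcal G_{\bar A}$ so that the isogeny reduces to $\phi$ or $p/\phi$. Put $R=T-p-1$. For a differential $\varpi$ on $\mathbb D$, define a rigid analytic function by
$$\Lambda(\varpi)(q)=\int_{R[q]}R\varpi,\qquad\text{so that}\quad d\Lambda(\varpi)=R^2\varpi.$$

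Each isomorphism $\beta:\mathcal G_{\bar A}\to\mathcal G_{\bar B}$ over $\mathbb F_p$ gives, by Serre–Tate, a map $i_\beta:\mathbb D\to X_U\times X_U$. Along it the two $p$-divisible groups are identified. So $i_\beta^*\mathcal K$ is a differential and $i_\beta^*\mathcal B_{\mathcal K}$ is a class in $H^2$. For both we use the polarisation of the first factor.

**Proposition 3.2.** *If $\mathcal K\in\pi^p\otimes\pi^{\vee p}$ is invariant under $N_\nu$, then $\Lambda(i_{\gamma_p}^*\mathcal K)(q_0)=0$.*

*Proof.* Write $\mathcal B=\mathcal B_{\mathcal K}$. Choose a level $U$, normal in $N$, at which its factors are defined. Choose a Galois number field $L\supset K$, unramified at $p$, over which they are defined and with $\rho(G_L)\subset U$. Let $k$ be the completion of $L$ at the chosen place. We first show that
$$\mathrm{inv}_k\,(i_\beta^*\mathcal B)(R[q_0])=\pm p^{-1}[k:\mathbb Q_p]\;\Lambda(i_\beta^*\mathcal K)(q_0).\tag{3.3}$$

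Suppose that $\beta$ comes from a prime-to-$p$ isogeny $\bar A\to\bar B$. Then $i_\beta$ is a branch of the graph of an element $g\in G(\mathbb A_f^p)$ commuting with $\phi$. Up to a common normalising constant, $i_\beta^*\mathcal B$ and $i_\beta^*\mathcal K$ are the restrictions to a residue disc of the class and the form attached to $(1\otimes g)\mathcal K$. These are invariant under $\phi$ and $p/\phi$. So $T_p$ restricts to $T$, and the class is Galois invariant on $\mathbb D$. Thus (3.3) follows from Proposition 3.1.

Such $\beta$ are dense, by Tate's theorem. The right side of (3.3) is continuous in $\beta$. So is the left side, because modulo $p^n$ the evaluation of a class is locally constant. This proves (3.3) for all $\beta$.

The pullbacks of $\mathcal T$ by $\mathbf s$ and $\mathbf b$ are the same $G_L$-module. Pull back the first factors of $\mathcal B$ by $\mathbf s$, using $\pi_1(\tilde X_L)=G_L$, and the second factors by $\mathbf b$. Their cup product is a class
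$$\mathcal B(\mathbf s,\mathbf b)\in H^2(L,\mathbb Z_p(1))\otimes\mathbb C.$$
We can do the same after dividing both by a subgroup $C$ of order $p$, over its field of definition. Let $c$ be the sum of the corestrictions over the Galois orbits of such $C$, minus $(p+1)\mathcal B(\mathbf s,\mathbf b)$.

The invariant of $c$ at the chosen place is the left side of (3.3) for $\beta=\gamma_p$. The tensor $\mathcal B$ is invariant under $G_{\mathbb Q}$ and under $N_\nu$. So, by (1.1) and (1.2), $c$ is invariant under $\mathrm{Gal}(L/\mathbb Q)$, and its invariants at all places above $p$ are equal. By global reciprocity, it remains to show that they vanish at finite places $v\nmid p$.

For this we may extend $L_v$. So assume that $B$ has good reduction, and that Frobenius acts on $\mathcal T$ by an element $\sigma\equiv1$ modulo $p$. Its eigenvalues are Weil numbers of weight one. We claim that $\mathcal D^\sigma=0$.

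This is clear if $\sigma$ is scalar. Otherwise $\sigma^{\mathbb Z_p}$ acts freely on $\mathbb P^1(\mathbb Z_p)$ outside at most two fixed points. An invariant $p$-adic measure vanishes on the free locus, because its masses are sums over orbits of arbitrarily large $p$-power order. A mass at a fixed point is multiplied by the inverse of an eigenvalue, so it vanishes too. This proves the claim.

Hence every class in $H^1(L_v,\mathcal D(1))$ is unramified, and the cup product of two such classes is zero. ∎

## §4. A theta function on $U(2,2)$

Fix $\ell_0\mid d$ with $\nu_{\ell_0}\ne1$, and two distinct primes $\ell_1,\ell_2\nmid pd$. Choose an imaginary quadratic field $E$ such that:

- $p$ is inert, and $\ell_1,\ell_2$ are split;
- no prime $\ell\mid d$ is split;
- for $\ell\mid d$, the character $\nu_\ell$ is trivial on norms from $E_\ell$ if and only if $\ell\ne\ell_0$.

Embed $O_E$ in $O$. Then $V=D$ is a Hermitian plane over $E$ of signature $(1,1)$. The group $G$ acts on it with determinant and similitude factor both equal to $\mathrm{nrd}$. The space $\mathbb V=V\oplus V$ is split of signature $(2,2)$. Put
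$$\mathbb G=\{g\in GU(\mathbb V):\det g=\mathrm{sim}(g)^2\}\ \supset\ G^{(2)}=\{(g_1,g_2)\in G^2:\mathrm{nrd}\,g_1=\mathrm{nrd}\,g_2\}.$$

After translating $\mathbf s$ and $\mathbf b$ by an element of $\hat O^\times$, we may assume that $\mathbf x$ lies on the identity component. Choose $g_0\in G(\mathbb A_f^p)$ such that $\mathbf bg_0^{-1}$ also does, at all levels prime to $p$.

We may change $\mathrm{nrd}\,g_0$ by any positive rational number prime to $p$. So we can arrange that $-\mathrm{nrd}\,g_0$ is a local norm from $E$ at every finite $\ell\ne\ell_0$. Put $\iota(g)=(g,g_0gg_0^{-1})$. As a representation of $\iota(G(\mathbb Q_\ell))$,
$$\mathbb V_\ell=V_\ell\otimes P_\ell,\qquad P_\ell=\langle1,\mathrm{nrd}\,g_0\rangle,$$
and the Hermitian plane $P_\ell$ is split for $\ell\ne\ell_0$.

**Proposition 4.1.** *There is a holomorphic automorphic form $\vartheta$ on $\mathbb G$, of weight one and level prime to $p$, with the following properties.*

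1. *It is invariant under $\iota(N_\nu)$.*
2. *It is non-zero on $SU(\mathbb V)(\mathbb A)$.*
3. *On $G^{(2)}(\mathbb A)$, each $\mathbb G(\mathbb A_f^p)$-translate of $\vartheta$ is a finite sum of elements of spaces $\pi^p\otimes\pi^{\vee p}$ with $\pi$ admissible.*
4. *For almost all $\ell$ split in $E$, there is an $SL_4(\mathbb Q_\ell)$-equivariant map from the Schwartz space of $\mathbb Q_\ell^4$ to automorphic forms. It is invariant under unitary dilations, and sends the characteristic function of the standard lattice to $\vartheta$.*

*Proof.* Let $\mu$ be a Hecke character of $E$, unramified at $p$, that extends the quadratic character of $E/\mathbb Q$. Together with an additive character, it defines Weil representations of $U(V)(\mathbb A)$ and $U(\mathbb V)(\mathbb A)$, with theta functions $\theta_\varphi$. We use the following standard facts (cf. [Harris-Kudla-Sweet]).

- On $U(V)\times U(V)$, the second representation is the tensor square of the first, compatibly with theta functions.
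- At a split prime, each is the unitary linear action of $GL_n$ on Schwartz functions, twisted by a component of $\mu$.
- If $P_\ell$ is split, then $h\in U(V_\ell)$ acts in the Weil representation of $V_\ell\otimes P_\ell$ by $\mu(\det h)$ times its linear action on the Schwartz space of $V_\ell$.
- Every irreducible representation of the compact group $U(V_{\ell_0})$ occurs in the Weil representation of $V_{\ell_0}\otimes P$ for one of the two Hermitian planes $P$ (theta dichotomy).

Let $\mathbb G(\mathbb A)^+$ be the subgroup where $\mathrm{sim}(g)=e\bar e$ for some idele $e$ of $E$. On it put
$$\vartheta_\varphi(g)=\int_{E^1\backslash\mathbb A_E^1}\mu(ez)^2\,\theta_\varphi\big(g(ez)^{-1}\big)\,dz .$$
Extend this by left $\mathbb G(\mathbb Q)$-invariance, and then by zero. We take the vacuum vector at infinity. For the appropriate sign of the additive character, $\vartheta_\varphi$ is then holomorphic of weight one. At $p$ we take the spherical vector.

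*Property (1).* If $P_\ell$ is split, the twists by $\mu$ cancel, and $\iota(g)$ acts through the linear action of $ge^{-1}$. For such $\ell\neq p$ we let $\varphi_\ell$ be the characteristic function of a stable lattice, in the second model above if $\ell$ splits in $E$ and in the third model otherwise. For almost all $\ell$ this is the spherical vector.

Suppose that $P_{\ell_0}$ is not split. The character $ge^{-1}\mapsto\nu_{\ell_0}(\mathrm{nrd}\,g)$ of $U(V_{\ell_0})$ is non-trivial and factors through the determinant. So it is non-trivial on the stabiliser of every non-zero vector, and does not occur in the Schwartz space of $V_{\ell_0}$. By dichotomy, its twist by $\mu\circ\det$ occurs for the non-split plane. Let $\varphi_{\ell_0}$ be a corresponding eigenvector. This is the only use of the hypothesis $\nu\ne1$.

In both cases $\vartheta_\varphi$ is invariant under $\iota(N^+)$, where $N^+\subset N_\nu$ is the finite index subgroup of elements whose reduced norm is a norm from $E$. Put
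$$\vartheta=\sum_{n\in N_\nu/N^+}\iota(n)\vartheta_\varphi.$$
This satisfies (1), and (4) follows from the model at split primes.

*Property (2).* Expand along the Siegel parabolic, in the Schrödinger model on $\mathbb A_E^2$. The non-zero indices of $\vartheta_\varphi$ are the matrices $x\bar x^t$ with $x\in E^2\setminus0$. The coefficient at such an index is a non-zero multiple of $\prod_\ell\int_{E^1_\ell}\varphi_\ell(zx)\,dz$.

At non-split primes, $\varphi_\ell$ is non-zero and $E^1_\ell$-invariant. At split primes, after a unipotent translation, it is a multiple of the characteristic function of a lattice. Since $E^2$ is dense in the finite adeles, some coefficient is non-zero.

Now let $n\notin N^+$. Then $\iota(n)\vartheta_\varphi$ either vanishes on $SU(\mathbb V)(\mathbb A)$, or has indices $a\,x\bar x^t$ for a rational number $a$ that is not a norm from $E$. So these terms cannot cancel $\vartheta_\varphi$.

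*Property (3).* It suffices to treat $\vartheta_\varphi$ for $\varphi=\varphi_1\otimes\varphi_2$, standard at $p$ and at infinity. Parseval's formula on $E^1\backslash\mathbb A_E^1$ gives a finite sum
$$\vartheta_\varphi(g_1,g_2)=\sum_\psi f_{\psi,\varphi_1}(g_1)\,f_{\psi^{-1},\varphi_2}(g_2),\qquad f_{\psi,\varphi}(g)=\int(\psi\mu)(ez)\,\theta_\varphi\big(g(ez)^{-1}\big)\,dz .$$
Here $\psi$ runs over chosen extensions of characters of $E^1\backslash\mathbb A^1_E$ to Hecke characters of finite order, unramified at $p$.

The forms $f_{\psi,\varphi}$ are holomorphic of weight one. By the model at split primes, their Satake parameters there are the two values of $\psi$. The Artin representation of any constituent is irreducible, and by Chebotarev it restricts on $G_E$ to $\psi\oplus\psi^c$, up to a fixed normalisation. So it is induced from $\psi$, and its trace at the inert prime $p$ is zero. Hence $f_{\psi,\varphi_1}$ lies in an admissible $\pi$, and $f_{\psi^{-1},\varphi_2}$ lies in $\pi^\vee$. ∎

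## §5. Proof of Theorem B

We keep the notation of §3 and §4. The pair $(\mathbf x,\mathbf bg_0^{-1})$ defines a point of the connected Shimura variety of $\mathbb V$. This variety classifies abelian fourfolds with an action of $O_E$, a prime-to-$p$ polarisation and a level structure. The form $\vartheta$ is a section of the determinant of one $E$-eigenspace of the Hodge bundle. On products of two surfaces this line bundle is $\omega\boxtimes\omega$.

The reduction of our point is $\mathcal A=\bar A\times\bar B$. Since $p$ splits in $F$ and is inert in $E$, the algebra $EF$ is a quartic CM field, and $\mathrm{End}^0_E(\mathcal A)=M_2(EF)$. Let $I$ be its special unitary group for the Rosati involution. It is simply connected and almost simple over $\mathbb Q$, and compact at infinity. The level structure embeds $I(\mathbb A_f^p)$ in $SU(\mathbb V)(\mathbb A_f^p)$. The group $I(\mathbb Z_p)=SL_2(O_{E,p})$ acts on $\mathcal A[p^\infty]$.

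The map $i_{\gamma_p}$ defines a deformation of $\mathcal A$ over $\mathbb D$. For $g=(g_p,g^p)\in I(\mathbb Z_p)\times I(\mathbb A_f^p)$, change the marking of its $p$-divisible group by $g_p$ and its level structure by $g^p$. By Serre–Tate this gives a new family over $\mathbb D$ with the same $p$-divisible group.

Let $\varpi_g$ be the value of $\vartheta$ on this family, viewed as a differential on $\mathbb D$, and put $\Lambda_g=\Lambda(\varpi_g)$. These depend continuously on $g$ and are left invariant under $I(\mathbb Z_{(p)})$. By weak approximation they are functions on $I(\mathbb Q)\backslash I(\mathbb A_f)$. Consider the closed set
$$\mathcal Z=\{g\in I(\mathbb A_f):\Lambda_g(q_0)=0\}.$$

**Proposition 5.1.** $\mathcal Z\ne I(\mathbb A_f)$.

*Proof.* Suppose the contrary. Choose a large prime $\ell$ split in $EF$. Choose $z\in\mathbb Z[\phi,1/\ell]^\times$ of norm one and infinite order. It acts on $\mathcal A$, commutes with $I$, and has determinant one over $E$. So $\Lambda_g$ is still defined when $g$ is multiplied by local components of $z$.

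The components away from $p\ell$ lie in $\iota(N_\nu)$ and fix $\vartheta$. The component $z_p$ acts on $\mathbb D$ by $q\mapsto q^w$, for some $w\in\mathbb Z_p^\times$ of infinite order, and commutes with $T$. Left invariance under $z$ therefore gives
$$\Lambda_{gz_\ell^m}(q)=\Lambda_g(q^{w^{-m}})\qquad(m\in\mathbb Z).$$

The group $I(\mathbb Q_\ell)=SL_2\times SL_2$ acts on $\mathbb Q_\ell^4=\mathbb Q_\ell^2\oplus\mathbb Q_\ell^2$, decomposed into eigenspaces of $\phi$. Let $y$ be the unitary dilation by $\ell$ on the first summand. Modulo dilations of the whole space, $z_\ell$ acts on the characteristic function of the lattice, and on its dilates, as a power of $y$.

Counting lattices shows that the first spherical Hecke operator of the first $SL_2$ acts on these functions as $\ell(y+y^{-1})+\ell-1$. So, by Proposition 4.1(4), the form $z_\ell^m\vartheta+z_\ell^{-m}\vartheta$ is a linear combination of $I(\mathbb Q_\ell)$-translates of $\vartheta$. Hence
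$$\Lambda_g(q_0^{\,a})+\Lambda_g(q_0^{1/a})=0$$
for all $a=w^m$.

The left side is analytic on $|a|=1$ and has infinitely many zeros, so it vanishes identically. Its two terms are power series in $a$ and in $a^{-1}$, and $\log q_0\ne0$. It follows that $\Lambda_g=0$. Thus $R^2\varpi_g=0$ for every $g$.

Fix $g^p$. Let $g_p$ run over the torus that acts by an element of $(F\otimes\mathbb Q_p)^1$ on $\bar A$ and by its inverse on $\bar B$. This replaces $i_{\gamma_p}$ by $i_\beta$, up to a reparametrisation commuting with $T$. Up to scalars, every $\beta$ near $\gamma_p$ arises in this way.

If $\beta$ comes from an isogeny, then, as in the proof of Proposition 3.2, $i_\beta^*(g^p\vartheta)$ is the restriction of a classical form of weight two and level prime to $p$. This form is invariant under $\phi$ and $p/\phi$. So $T_p$ preserves the relevant component and restricts to $T$. By the Weil bound $T_p-p-1$ is injective, so the form vanishes there.

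By continuity $\varpi_{(1,g^p)}=0$ for all $g^p$. By left invariance and weak approximation, $\varpi_{(g_p,1)}=0$ for all $g_p\in SL_2(O_{E,p})$.

The deformation space of $\mathcal A$ is a formal torus. Its cocharacters are the Hermitian forms on $O_{E,p}^2$, and $i_{\gamma_p}$ is the subtorus of a non-degenerate form. The multiples of the $SL_2(O_{E,p})$-translates of this form are Zariski dense. So the Taylor series of $\vartheta$ in logarithmic coordinates is zero. This contradicts Proposition 4.1(2). ∎

For $\ell=\ell_1,\ell_2$, let $\mathcal M_\ell\cong M_2(E_\ell)$ be the $E_\ell$-subalgebra of $\mathrm{End}_E^0(\mathcal A)\otimes\mathbb Q_\ell$ generated by the two projectors and $\gamma_\ell^{\pm1}$. It is the commutant of $\iota(G(\mathbb Q_\ell))$. Put $H_\ell=\mathcal M_\ell\cap I(\mathbb Q_\ell)$. The inclusion $H_\ell\subset I(\mathbb Q_\ell)$ is isomorphic to $SL_2(\mathbb Q_\ell)\subset SL_2(F\otimes\mathbb Q_\ell)$.

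**Lemma 5.2.** $H_{\ell_1}H_{\ell_2}\subset\mathcal Z$.

*Proof.* For $h$ in this group, $h\vartheta$ is again invariant under $\iota(N_\nu)$. By Proposition 4.1(3), the function $(h\vartheta)(g_1,g_2g_0^{-1})$ is given on its domain by a sum of tensors $\mathcal K\in\pi^p\otimes\pi^{\vee p}$. After averaging, each $\mathcal K$ is $N_\nu$-invariant. Now apply Proposition 3.2. ∎

**Lemma 5.3.** *Let $\ell\in\{\ell_1,\ell_2\}$ and $g\in I(\mathbb Q_\ell)$. If $gH_\ell\subset\mathcal Z$, then $g\mathcal M_\ell g^{-1}$ is defined over $\mathbb Q$.*

*Proof.* Put $H'=gH_\ell g^{-1}$. By Proposition 5.1, $I(\mathbb Q)H'$ is not dense in $I(\mathbb A_f)$. By strong approximation, there is a congruence lattice $\Sigma\subset I(\mathbb Q)$ in $I(\mathbb Q_\ell)$ such that $\Sigma H'$ is not dense in $I(\mathbb Q_\ell)$.

The group $H'$ is generated by unipotent one-parameter subgroups. So by [Ratner], Theorem 2, the closure of $\Sigma H'$ is $\Sigma H''$, for a closed subgroup $H''\supset H'$ in which $\Sigma\cap H''$ is a lattice.

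An open subgroup containing $H'$ would contain both unipotent radicals, by conjugating with the split torus of $H'$. It would then be all of $I(\mathbb Q_\ell)$. So $H''$ is not open. As $\mathrm{Lie}\,H'$ is a maximal subalgebra, $H''$ has the same Lie algebra as $H'$, and so contains it with finite index. Thus $\Sigma\cap H'$ is a lattice in $H'$, and is Zariski dense. It consists of rational elements, and its $E_\ell$-span is $g\mathcal M_\ell g^{-1}$. ∎

The next statement is the isogeny theorem announced in §0.

**Proposition 5.4.** *There is an $O$-linear isogeny $\beta:\bar A\to\bar B$ with $\gamma_\ell\in\mathbb Q_\ell\,\beta$ for all $\ell\nmid pd$.*

*Proof.* By Lemmas 5.2 and 5.3, $\mathcal M_{\ell_1}=\mathcal M\otimes\mathbb Q_{\ell_1}$ for a rational algebra $\mathcal M$. Let $H\subset I$ be the corresponding form of $SL_2$. By strong approximation for $H$ and Lemma 5.2, $\mathcal Z$ contains $H(\mathbb A_f)H_{\ell_2}$.

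By Lemma 5.3, all conjugates of $\mathcal M_{\ell_2}$ under $H(\mathbb Q_{\ell_2})$ are therefore rational, so there are only countably many. Hence an open subgroup of $H(\mathbb Q_{\ell_2})$ normalises $H_{\ell_2}$. The two groups then have the same Lie algebra, and $\mathcal M_{\ell_2}=\mathcal M\otimes\mathbb Q_{\ell_2}$.

The $D$-linear maps from $\bar A$ to $\bar B$ in $\mathcal M_\ell$ form the line $\mathbb Q_\ell\gamma_\ell$. So $\gamma_{\ell_1}$ and $\gamma_{\ell_2}$ lie on one rational line. This conclusion does not involve $E$, and $\ell_1,\ell_2$ were arbitrary. ∎

*Proof of Theorem B.* Suppose that $s$ is not geometric. Take $\beta$ primitive in Proposition 5.4. It is then an isomorphism at every $\ell\nmid pd$.

Since $\bar A$ is ordinary, the $p$-part of the kernel of $\beta$ is the kernel of some $\phi^i(p/\phi)^j$. At $\ell\mid d$, every $O$-stable subgroup is the kernel of a two-sided ideal. So $\bar A$ and $\bar B$ differ by an Atkin–Lehner involution.

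Let $Z$ be the finite fibre of $X\to\mathbf X/N$ over the image of $\mathbf b$. We have shown that $x_p$ is congruent to a point of $Z$ for almost all primes $p$ that split in $K$ and are ordinary for $B$. By Proposition 1.2 and Lemma 1.1, $s$ is geometric. This contradiction proves Theorem B. ∎

*Proof of Theorem C.* Let $s$ be any section. Every sufficiently small neighbourhood $X'$ of $s$ maps to a twist of $X_{U_0}$, which is a proper curve étale over $\mathcal X_\nu$. This map extends to the smooth compactification $\bar X'$, which has genus at least two. The induced section of $\bar X'$ is Selmer by [OpenAI], so by Theorem B it comes from a unique rational point. These points are compatible as $X'$ varies, so $s$ is geometric. ∎

*Proof of Corollary D.* Take $d=6$. The full Atkin–Lehner quotient is the triangle orbifold $(2,4,6)$. Its elliptic generators have reduced norms $6,2,3$ modulo squares (cf. [Elkies], §3).

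Let $(F_0,\ell_0)$ be $(\mathbb Q(\sqrt{-3}),3)$ or $(\mathbb Q(\sqrt{-1}),2)$, and let $\nu$ be the local character of $F_0$ at $\ell_0$. Evaluating $\nu$ on $6,2,3$ shows that $\mathcal X_\nu$ has genus zero and signature $(2,6,6)$ or $(3,4,4)$ respectively.

The two points of equal order have complex multiplication by $O_{F_0}$. We check that they are rational. The group $G_{F_0}$ acts on them through $\hat O_{F_0}^\times\subset N_\nu$. Complex conjugation acts through an element $a\in D^\times\cap N$ that induces the conjugation of $F_0$. Since $D$ is ramified at $\ell_0$, the number $a^2$ is not a local norm from $F_0$ there. Neither is $-1$, so $\nu(\mathrm{nrd}\,a)=\nu(-a^2)=1$.

So all three orbifold points are rational, and $\mathcal X_\nu$ is the root stack of $\mathbb P^1_{\mathbb Q}$ at $0,1,\infty$ with the stated orders. The function $t$ therefore defines a morphism $X\to\mathcal X_\nu$, and Theorem C applies. For the three families, take $t=-ax^6/b$, $t=-ax^4/b$ and $t=ax^6/cz^6$. ∎
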